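\documentclass{article}

\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}
\usepackage[shortlabels]{enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dx}{\, \mathrm{d} x}
\newcommand{\dt}{\, \mathrm{d} t}
\newcommand{\loc}{\mathrm{loc}}

\DeclareMathOperator{\BV}{BV}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\numberwithin{equation}{section}

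\begin{document}

\title{\bf BV estimates for non-convex Hamilton-Jacobi equations in the plane:\\
the conservation law point of view}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove a total variation estimate for the gradient of the viscosity solution of a Hamilton-Jacobi equation in two space dimensions, when the Hessian of the Hamiltonian has negative determinant. Such Hamiltonians are neither convex nor concave. The estimate holds for large data and is uniform in time. We deduce that the gradient is the unique BV weak solution of the associated system of conservation laws whose shocks satisfy Oleinik's condition. This extends to the plane the one-dimensional link between viscosity and entropy solutions. The proof relies on a viscosity adapted to the Hamiltonian, for which an elliptic combination of the second derivatives is exactly conserved. We also show that uniqueness holds precisely when the determinant is non-positive. In dimension $d\ge2$, and among Hamiltonians whose Hessian is nowhere zero, the estimate holds precisely when $d=2$ and the determinant does not vanish.
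\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\bigskip

\section{Introduction}

This article deals with the gradient of solutions of Hamilton-Jacobi (HJ) equations whose Hamiltonian is neither convex nor concave. On the real line, the derivative of the viscosity solution is the entropy solution of a scalar conservation law. N.~Forcadel, C.~Imbert and R.~Monneau \cite{FIM} showed that this correspondence needs no convexity, even if the Hamiltonian jumps at a point. Their proof uses BV estimates, strong traces and the germs of \cite{AKR}. All these tools belong to the scalar $L^1$ theory.

In several space dimensions the gradient solves a system, and the scalar theory does not apply. For uniformly convex Hamiltonians, semiconcavity takes its place. Without convexity, the general theory provides a Lipschitz function and no bound on its second derivatives. To our knowledge this is so even for $u_t+u_{x_1}u_{x_2}=0$ with smooth data. One therefore does not know whether the gradient has a rectifiable set of shocks, on which an entropy condition could be written.

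Our main contribution is a BV estimate for the gradient, valid for every smooth Hamiltonian in the plane whose graph is saddle shaped. It gives a global BV theory for large data for a class of nonlinear systems in two space dimensions.

A second contribution concerns uniqueness. In the plane, a condition on shocks says nothing about the points where several waves meet, while the definition of viscosity solutions tests every point. We prove that, for saddle Hamiltonians, the condition on shocks implies all the other viscosity inequalities. Finally, we determine the Hamiltonians for which each of these two results can hold.

\subsection{Hamilton-Jacobi equations and systems of conservation laws}

Let $H\in C^\infty(\R^d)$. Except in the second part of Theorem~\ref{t:class}, we take $d=2$. We consider the equation
\begin{equation}\label{eq:hj}
\begin{cases}
u_t+H(\nabla u)=0, & t>0,\ x\in\R^d,\\
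u(0,\cdot)=u_0,
\end{cases}
\end{equation}
and the system obtained by differentiating it in space,
\begin{equation}\label{eq:cl}
\begin{cases}
v_t+\nabla \big(H(v)\big)=0, & t>0,\ x\in\R^d,\\
v(0,\cdot)=v_0:=\nabla u_0.
\end{cases}
\end{equation}
Throughout, $K\subset\R^d$ is a compact convex set, of any size, and
\begin{equation}\label{e:data}
u_0 \text{ is Lipschitz continuous},\qquad v_0\in K \text{ a.e.},\qquad v_0\in\BV_\loc(\R^d).
\end{equation}
Our main assumption is the \emph{saddle condition}
\begin{equation}\label{e:saddle}
d=2\qquad\text{and}\qquad \det D^2H<0\ \text{ on } K.
\end{equation}
It is satisfied by $p_1p_2$, and by $H_1(p_1)-H_2(p_2)$ with $H_1'',H_2''>0$. It is also the signature of the growth speeds in the anisotropic KPZ class, see \cite{BT}.

By an \emph{entropy solution} of \eqref{eq:cl} we mean a weak solution of locally bounded variation whose traces on shocks satisfy Oleinik's chord condition. See Definition~\ref{d:entropy}.

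\subsection{A viscous approximation}

Under \eqref{e:saddle}, we construct in Lemma~\ref{l:field} a smooth vector field $a$, defined near $K$, such that
\begin{equation}\label{e:a}
A:=\tfrac12\big(Da+Da^T\big) \text{ is positive definite}\qquad\text{and}\qquad A:\cof D^2H=0 .
\end{equation}
We fix this field and approximate \eqref{eq:hj} by the uniformly parabolic equation
\begin{equation}\label{eq:visc}
u^\eps_t+H(\nabla u^\eps)=\eps\dive a(\nabla u^\eps),\qquad u^\eps(0,\cdot)=u_0 .
\end{equation}

The following formal computation explains this choice. If $u$ is a smooth solution of \eqref{eq:hj} and $b=DH(\nabla u)$, the entries of $M=\nabla^2u$ satisfy
\[
\partial_tM_{kl}+\dive(M_{kl}\,b)=\det M\,\big(\cof D^2H(\nabla u)\big)_{kl}.
\]
The quadratic source term points in a single direction of the three-dimensional space of symmetric matrices. By \eqref{e:a}, it is not seen by $m=\dive a(\nabla u)$, which is thus a conserved density. This remains exactly true for \eqref{eq:visc}.

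A bound on $m$ in $L^1$ does not control $M$ in $L^1$. However, where $m$ is small compared with $M$, the determinant of $M$ is negative and the source term has a useful sign. This leads to the functional
\begin{equation}\label{e:functional}
\int \max\Big(|m|,\ \kappa\big(|M|-\Lambda\dive b\big)\Big)\dx,
\end{equation}
with $\Lambda$ large and $\kappa$ small. It dominates $\kappa\int|M|\dx$ because $\dive b$ has zero mean. We show that its growth is bounded by the dissipation of $\int|m|\dx$.

\subsection{Main results}

Our first theorem identifies the two notions of solution.

\begin{theo}[Link between HJ equations and conservation laws in the plane]\label{t:link}
Assume \eqref{e:data} and \eqref{e:saddle}. Then \eqref{eq:cl} has a unique entropy solution $v$. It is given by $v=\nabla u$, where $u$ is the viscosity solution of \eqref{eq:hj}.
\end{theo}

The existence part comes from the following estimate, which is the core of the article.

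\begin{theo}[BV estimate]\label{t:bv}
Let $d=2$ and assume that $\det D^2H$ does not vanish on $K$. There is a constant $C$, depending only on $H$ and $K$, with the following property. If $u_0$ satisfies \eqref{e:data}, $u$ is the viscosity solution of \eqref{eq:hj} and $v=\nabla u$, then for all $t,r>0$,
\begin{equation}\label{e:bv-loc}
|\nabla v(t)|(B_r)\le C\,|\nabla v_0|\big(B_{C(r+t)}\big).
\end{equation}
In particular, for all $t>0$,
\begin{equation}\label{e:bv}
|\nabla v(t)|(\R^d)\le C\,|\nabla v_0|(\R^d).
\end{equation}
\end{theo}

\begin{rem}
The saddle case is the important one. When $\det D^2H>0$, it is classical that $v(t)\in\BV_\loc$ for $t>0$, and we only add the linear form of the bound.
\end{rem}

\begin{rem}
By the structure theory of BV functions \cite{AFP}, the shocks of $u$ form a countably rectifiable subset of space-time, and $\nabla u$ has strong traces on both sides of any Lipschitz surface.
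\end{rem}

\begin{rem}
Monotone schemes approximate $u$ with an error $O(\Delta x^{1/2})$ in $L^\infty$ on bounded time intervals \cite{CL84}. By \eqref{e:bv-loc}, difference quotients of the numerical solution with step $h$ approximate $v(t)$ in $L^1_\loc$ with an error $O(h+\Delta x^{1/2}/h)$. The choice $h\sim\Delta x^{1/4}$ gives an approximation of the entropy solution of order $1/4$.
\end{rem}

The saddle case of Theorem~\ref{t:bv} follows from a uniform bound for \eqref{eq:visc}. We state it for data whose gradient is periodic with respect to a square lattice, and we denote by $\T$ the corresponding torus.

\begin{theo}[Convergence of the viscous approximation]\label{t:visc}
Assume \eqref{e:saddle}. Let $u_0$ be smooth, with a periodic gradient taking its values in $K$. There is $\eps_0>0$ such that, for $0<\eps\le\eps_0$ and $t>0$,
\[
\|\nabla^2u^\eps(t)\|_{L^1(\T)}\le C\|\nabla^2u_0\|_{L^1(\T)},\qquad
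\|\nabla u^\eps(t)-\nabla u(t)\|^2_{L^2(\T)}\le C\sqrt{\eps t}\,\|\nabla^2u_0\|_{L^1(\T)} .
\]
The constant $C$ depends only on $H$ and $K$. In particular it does not depend on the period.
\end{theo}

\paragraph{Open questions.} Does the uniform BV bound hold, for every saddle Hamiltonian, with the usual viscosity $\eps\Delta u$ or with a monotone scheme? Our proof uses the special form of \eqref{eq:visc}. We also leave open the case, studied on the line in \cite{FIM}, of a Hamiltonian that jumps across an interface.
\medskip

The last theorem shows that the assumptions on the dimension and on the determinant are dictated by the problem.

\begin{theo}[Classification of Hamiltonians]\label{t:class}
Let $H\in C^\infty(\R^d)$.
\begin{enumerate}[(i)]
\item\label{i:uniq} Let $d=2$. Entropy solutions of \eqref{eq:cl} are unique, for every $K$ and all data satisfying \eqref{e:data}, if and only if $\det D^2H\le0$ everywhere.
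\item\label{i:bv} Let $d\ge2$ and assume that $D^2H(p)\neq0$ for all $p$. Estimate \eqref{e:bv} holds for every $K$, with a constant depending only on $H$ and $K$, if and only if $d=2$ and $\det D^2H$ vanishes nowhere.
\end{enumerate}
\end{theo}

\subsection{Brief review of literature}

\paragraph{Viscosity solutions and entropy solutions.}
For the equivalence on the line we refer to \cite{KR}. With a discontinuous Hamiltonian, it was obtained in \cite{CFGM} in the convex case and in \cite{FIM} for coercive Hamiltonians. In several dimensions, the relation between \eqref{eq:hj} and \eqref{eq:cl} is discussed in the book by P.-L.~Lions \cite{Lions}, and it is used for numerical purposes by S.~Jin and Z.~Xin \cite{JX}. Our notion of entropy solution is modelled on the scalar BV theory of A.~I.~Vol'pert \cite{Vol} and on the condition of O.~A.~Oleinik \cite{Ol}. For functions that are smooth on both sides of a single smooth surface, the equivalence between this condition and the viscosity inequalities is in \cite{CEL}. P.~Bernard \cite{Ber} studies generalised entropy conditions for semiconcave solutions.

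\paragraph{Regularity of the gradient.}
For uniformly convex Hamiltonians, S.~Bianchini, C.~De Lellis and R.~Robyr \cite{BDR} improved the classical BV regularity to SBV. S.~Bianchini, P.~Dutta and K.~T.~Nguyen \cite{BDN} showed that a strictly convex Hamiltonian with degenerate Hessian need not turn Lipschitz data into solutions with BV gradient. For general Hamiltonians, Hopf's formula \cite{BE} covers convex or concave data. L.~C.~Evans \cite{Ev10,Ev14} investigated the shocks of non-convex equations by adjoint and envelope methods. V.~Roos \cite{Roos} proved that the viscosity solution can leave the wavefront generated by characteristics, in particular for a saddle Hamiltonian. We are not aware of an earlier BV estimate for general data and a non-convex Hamiltonian in dimension $d\ge2$.

\paragraph{Multidimensional systems.}
J.~Rauch \cite{Rauch} showed that BV estimates fail for most hyperbolic systems in several dimensions, because they fail for the linearised system. This obstruction is absent here: on gradient fields, the linearisation of \eqref{eq:cl} at a constant is a transport equation. The obstruction behind Theorem~\ref{t:class}~\ref{i:bv} is nonlinear.

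\paragraph{Growth models.}
The closest antecedent of our method is due to A.~Borodin and F.~Toninelli \cite{BT}. They observed that if the flow of \eqref{eq:hj} preserves the Euler-Lagrange equation of a convex surface tension, then $\det D^2H\le0$. For dimer models, they characterised the Hamiltonians with this property, as long as the solution stays smooth. The conservation law for $m$ is a viscous and inhomogeneous counterpart of their computation. Lemma~\ref{l:field} shows that a suitable elliptic operator exists for every saddle Hamiltonian, if it is not required to be variational.

\subsection{Organisation of the article}

Section~\ref{s:prelim} contains the definitions and the description of blow-ups. In Section~\ref{s:criterion} we prove that it is enough to check the viscosity inequalities outside a set of zero area. Section~\ref{s:visc} is the main one: it studies \eqref{eq:visc} and proves Theorem~\ref{t:visc}. Theorems~\ref{t:bv} and~\ref{t:link} are derived in Section~\ref{s:bv}, and Theorem~\ref{t:class} in Section~\ref{s:class}.

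\paragraph{Notation.}
The symbol $\nabla$ denotes derivatives in $x$, and $D$ derivatives in $p$. For matrices, $X:Y=\tr(X^TY)$ and $|X|^2=X:X$. For a symmetric $2\times2$ matrix, $\cof X=(\tr X)I-X$. The open ball of radius $r$ is $B_r$, or $B_r(y)$ if its centre is $y$. The two-dimensional Hausdorff measure in space-time is $\cH^2$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $H$ and $K$, and so are the constants in $O(\cdot)$.

\section{Germs, entropy solutions and viscosity solutions}\label{s:prelim}

\subsection{Viscosity solutions}

Let $\partial^-w(z)$ and $\partial^+w(z)$ be the Fr\'echet sub- and superdifferential of $w$ at a point $z=(t,x)$. Their elements are written $(q,p)\in\R\times\R^d$. A Lipschitz function $w$ is a \emph{super-solution} if $q+H(p)\ge0$ on $\partial^-w(z)$ for every $z$ with $t>0$. It is a \emph{sub-solution} if $q+H(p)\le0$ on $\partial^+w(z)$, and a \emph{viscosity solution} if both properties hold. The two properties are exchanged by
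\begin{equation}\label{e:sym}
w\mapsto -w,\qquad H\mapsto -H(-\,\cdot\,),\qquad K\mapsto -K,
\end{equation}
which changes the sign of the Hessian of $H$.

We use the following classical facts \cite{CL83,CEL,Lions}. If $\nabla u_0\in K$, then \eqref{eq:hj} has a unique Lipschitz viscosity solution. It satisfies the equation a.e., its gradient lies in $K$, and it depends only on the restriction of $H$ to $K$. The solution map is a contraction for the uniform norm. Viscosity solutions are stable under locally uniform convergence of the solutions and of the Hamiltonians. Finally, the speed of propagation is finite: if two such data agree in $B_R(y)$, the solutions at time $t$ agree in $B_{R-Ct}(y)$.

\subsection{Germs and entropy solutions}

From now on $d=2$, until Section~\ref{s:class}.

\begin{defi}[Oleinik's germ]\label{d:germ}
Let $\nu\in\R^2$ be a unit vector. The set $\cG_\nu$ consists of the pairs $(v^-,v^+)$ such that $v^+-v^-=\lambda\nu$ for some $\lambda\in\R$ and
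\[
\lambda\Big[H\big((1-s)v^-+sv^+\big)-(1-s)H(v^-)-sH(v^+)\Big]\ge0\qquad\text{for all } s\in[0,1].
\]
\end{defi}

Let $v\in\BV_\loc((0,\infty)\times\R^2)$. By the Federer-Vol'pert theorem \cite[Theorem~3.78]{AFP}, $\cH^2$-almost every point is either a point of approximate continuity of $v$ or an approximate jump point. At a jump point there are a normal and two distinct traces $v^\pm$, with $v^+$ on the side towards which the normal points.

\begin{defi}[Entropy solutions]\label{d:entropy}
A function $v\in\BV_\loc((0,\infty)\times\R^2)$ with values in $K$ is an \emph{entropy solution} of \eqref{eq:cl} if the following two conditions hold.
\begin{itemize}
\item For every $\phi\in C_c^\infty([0,\infty)\times\R^2)$,
\[\iint \big(v\,\phi_t+H(v)\nabla\phi\big)\dx\dt+\int v_0\,\phi(0,\cdot)\dx=0.\]
\item At $\cH^2$-almost every jump point, the normal is a positive multiple of a vector $(-\sigma,\nu)$ with $|\nu|=1$, and $(v^-,v^+)\in\cG_\nu$.
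\end{itemize}
\end{defi}

If $v$ satisfies the first condition, we call $w=u_0-\int_0^tH(v)\,\mathrm ds$ its \emph{potential}. In the sense of distributions, $\nabla w=v$ and $w_t=-H(v)$. Hence $w$ is Lipschitz continuous, and $w(0,\cdot)=u_0$.

\subsection{Blow-ups}

\begin{lem}[Blow-ups of the potential]\label{l:blowup}
Let $v\in\BV_\loc$ be a weak solution with values in $K$, and let $w$ be its potential. Let $z$ be a point of approximate continuity or a jump point of $v$. Then $(w(z+r\,\cdot)-w(z))/r$ converges locally uniformly, as $r\to0$, to a function $w_z$, and $\partial^\pm w(z)\subset\partial^\pm w_z(0)$.

In the first case, $w_z$ is a linear solution of the HJ equation. In the second case, the normal is a positive multiple of some $(-\sigma,\nu)$ with $|\nu|=1$, and $w_z$ is a viscosity solution in $\R^3$ if and only if $(v^-,v^+)\in\cG_\nu$.
\end{lem}

\begin{proof}
The rescaled functions are uniformly Lipschitz, they vanish at $0$, and their space-time gradients converge in $L^1_\loc$. This gives the convergence. The inclusions follow from the definition of $\partial^\pm$.

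If $v$ has approximate limit $\bar v$ at $z$, the gradient of $w_z$ is $(-H(\bar v),\bar v)$. At a jump point, it equals $P^\pm=(-H(v^\pm),v^\pm)$ on the two sides of a plane. As $w_z$ is continuous, $P^+-P^-$ is normal to this plane. Since $v^+\ne v^-$, the normal has the stated form and $P^+-P^-=\lambda(-\sigma,\nu)$ with $\lambda\ne0$.

If $\lambda>0$, then $w_z(\zeta)=\max(P^-\cdot\zeta,P^+\cdot\zeta)$. On the plane, its superdifferential is empty and its subdifferential is the segment $[P^-,P^+]$. The inequality $q+H(p)\ge0$ on this segment is the one in Definition~\ref{d:germ}. If $\lambda<0$, then $w_z$ is a minimum and the argument is symmetric.
\end{proof}

\section{Criteria for viscosity and entropy solutions}\label{s:criterion}

The next result needs no BV regularity, and the exceptional set need not be closed.

\begin{pro}[Sets of zero area are removable]\label{p:removable}
Assume that $\det D^2H\le0$ on $K$. Let $w$ be Lipschitz continuous in $(0,\infty)\times\R^2$ with $\nabla w\in K$ a.e., and let $E$ be a set with $\cH^2(E)=0$. If $q+H(p)\ge0$ on $\partial^-w(z)$ for all $z\notin E$, then $w$ is a super-solution. The analogous statement holds for sub-solutions.
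\end{pro}

\begin{proof}
By \eqref{e:sym} it is enough to treat super-solutions. Let $S$ be the closure of the union of all the sets $\partial^-w(z)$. It is a compact subset of $\R\times K$. Suppose, for a contradiction, that $q+H(p)$ takes a negative value on $S$.
\medskip

\noindent{\sc Step 1: an extremal subgradient.}
Let $\tilde H(p)=H(p)-\gamma|p|^2$, and let $(q_0,p_0)$ minimise $q+\tilde H(p)$ on $S$. If $\gamma>0$ is small, then $q_0+H(p_0)<0$. Put $\beta=D\tilde H(p_0)$ and
\[
\bar w(t,x)=w(t,x+t\beta)-q_0t-p_0\cdot(x+t\beta).
\]
The function $\bar w$ has subgradients arbitrarily close to $0$. All its subgradients $(q,p)$ satisfy
\[
q\ge h(p):=\tilde H(p_0)+\beta\cdot p-\tilde H(p_0+p).
\]
Outside a linear image of $E$, which we still call $E$, they also satisfy
\[
q\ge k(p):=-q_0+\beta\cdot p-H(p_0+p).
\]
We have $k(0)>0$, $h(0)=0$ and $Dh(0)=0$. Since $D^2H(p_0)$ has a non-positive eigenvalue, $D^2h(0)$ has a positive one. After a rotation, $\partial^2_{p_1}h(0)>0$.

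Choose $\delta>0$ such that $h(\pm\delta,0)>0$ and $k>0$ on $[-\delta,\delta]\times\{0\}$. By continuity there are $\mu,\tau>0$ such that, for all $(q,p)\in\partial^-\bar w(z)$ with $|p_1|\le\delta$ and $|p_2|\le\tau$,
\begin{equation}\label{e:gap}
q\ge\mu\qquad\text{if } |p_1|=\delta \text{ or } z\notin E.
\end{equation}
Now pick a point where $\bar w$ has a subgradient with $|q|<\mu/2$, $|p_1|<\delta/2$ and $|p_2|<\tau/2$. Translating, we assume that this point is the origin and that $\bar w(0)=0$. Then, for some $r>0$,
\begin{equation}\label{e:below}
\bar w(t,y)+\delta|y_1|+\tau|y_2|\ge-\tfrac34\mu|t|+\tfrac14\delta|y_1|+\tfrac14\tau|y_2|\qquad\text{on }[-r,r]^3.
\end{equation}

\noindent{\sc Step 2: reduction to one space variable.}
For $\alpha>0$, define the Lipschitz function
\[
W(t,\xi)=\min_{y\in[-r,r]^2}\Big\{\bar w(t,y)+\delta|y_1-\xi|+\tau\sqrt{y_2^2+\alpha^2}\Big\}.
\]
Compare with $y=0$ and use \eqref{e:below}. We find $r'>0$ such that the minimisers lie in the open square whenever $|t|,|\xi|,\alpha<r'$.

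Let $W$ be differentiable at such a point $(t,\xi)$, and let $y$ be a minimiser. For $(t',y')$ close to $(t,y)$,
\[
\bar w(t',y')\ge W(t',\xi+y_1'-y_1)-\delta|y_1-\xi|-\tau\sqrt{(y_2')^2+\alpha^2},
\]
with equality at $(t,y)$. So $\partial^-\bar w(t,y)$ contains an element with $q=W_t$, $p_1=W_\xi$ and $|p_2|\le\tau$. We always have $|W_\xi|\le\delta$. If $y_1\neq\xi$, then $|W_\xi|=\delta$, because $\delta|y_1-\cdot|$ plus a constant touches $W(t,\cdot)$ from above at $\xi$. If $y_1=\xi$, then $(t,y)\notin E$, unless $(t,\xi)$ belongs to the projection of $E$ on the first two coordinates. This projection has zero Lebesgue measure. Thus \eqref{e:gap} gives $W_t\ge\mu$ a.e.\ in $(-r',r')^2$.

Fix $s\in(0,r')$. We have $W(0,0)\le\tau\alpha$, and $W(-s,0)\ge-\frac34\mu s$ by \eqref{e:below}. Hence
\[
\mu s\le W(0,0)-W(-s,0)\le\tau\alpha+\tfrac34\mu s .
\]
This is false for small $\alpha$.
\end{proof}

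\begin{pro}[A criterion for entropy solutions]\label{p:criterion}
Assume \eqref{e:data}, and let $u$ be the viscosity solution of \eqref{eq:hj}.
\begin{enumerate}[(i)]
\item\label{c:1} If $\nabla u\in\BV_\loc((0,\infty)\times\R^2)$, then $\nabla u$ is an entropy solution of \eqref{eq:cl}.
\item\label{c:2} If $\det D^2H\le0$ on $K$, then every entropy solution of \eqref{eq:cl} is equal to $\nabla u$.
\end{enumerate}
\end{pro}

\begin{proof}
Since $u$ solves the equation a.e., $\nabla u$ is a weak solution with potential $u$. The blow-ups of $u$ are viscosity solutions by stability, so \ref{c:1} follows from Lemma~\ref{l:blowup}.

Let $v$ be an entropy solution with potential $w$. By Lemma~\ref{l:blowup}, $w_z$ is a viscosity solution for $\cH^2$-almost every $z$. At these points $w$ satisfies both viscosity inequalities, since $\partial^\pm w(z)\subset\partial^\pm w_z(0)$. Proposition~\ref{p:removable} shows that $w$ is a viscosity solution, so $w=u$.
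\end{proof}

\section{The viscous approximation}\label{s:visc}

In this section we assume \eqref{e:saddle}.

\subsection{Construction of the viscosity}

\begin{lem}[The adapted vector field]\label{l:field}
There are a convex open set $\Omega\supset K$ and $a\in C^\infty(\Omega;\R^2)$ satisfying \eqref{e:a} in $\Omega$.
\end{lem}

\begin{proof}
Take a bounded convex open set $\Omega\supset K$ with $\det D^2H<0$ on $\overline\Omega$. Near $\overline\Omega$, the matrix $S=((D^2H)^2)^{-1/2}$ is smooth and positive definite. The eigenvalues of $S\,D^2H$ are $1$ and $-1$, so $S:D^2H=0$. Extend $S$ from $\overline\Omega$ to a smooth positive definite field on a closed disc $\overline{\mathcal O}$, with $\overline\Omega\subset\mathcal O$.

By the maximum principle and the Fredholm alternative, the Dirichlet problems in $\mathcal O$ for $S_{ij}\partial_{ij}$ and for its adjoint are uniquely solvable \cite{GT}. Choose $f\in C_c^\infty(\mathcal O\setminus\overline\Omega)$ with $f\ge0$ and $f\not\equiv0$, and solve
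\[
\partial_{ij}(\mu S_{ij})=-f\ \text{ in }\mathcal O,\qquad \mu=0\ \text{ on }\partial\mathcal O .
\]
Let $g\ge0$ be smooth, and let $\phi$ solve $S_{ij}\partial_{ij}\phi=-g$ with zero boundary values. Then $\phi\ge0$ and $\int\mu g=\int f\phi\ge0$. Hence $\mu\ge0$, and $\mu>0$ in $\mathcal O$ by the strong maximum principle.

In $\Omega$, set $A=\mu\cof S$. This matrix is positive definite, and $A:\cof D^2H=\mu\,S:D^2H=0$. The equation for $\mu$ reads
\[
\partial_{22}A_{11}-2\partial_{12}A_{12}+\partial_{11}A_{22}=0\quad\text{in }\Omega,
\]
which is Saint-Venant's compatibility condition. As $\Omega$ is convex, there is therefore a function $\omega$ with $D\omega=(\partial_2A_{11}-\partial_1A_{12},\ \partial_2A_{12}-\partial_1A_{22})$. The fields $(A_{11},A_{12}+\omega)$ and $(A_{12}-\omega,A_{22})$ are then curl free. We take for $a_1$ and $a_2$ their potentials.
\end{proof}

\subsection{Maximum principle and regularity}

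The function $U(t,x)=\eps^{-1}u^\eps(\eps t,\eps x)$ solves
\begin{equation}\label{eq:unit}
U_t+H(\nabla U)=\dive a(\nabla U)=A(\nabla U):\nabla^2U .
\end{equation}
We work with this equation, with constants that do not depend on the period. Given $\eta\in(0,1]$, we say that a datum $U_0$ is \emph{$\eta$-flat} if it is smooth, its gradient is periodic with values in $K$, and
\[
\|\nabla^kU_0\|_{L^\infty}\le\eta\qquad\text{for }2\le k\le5 .
\]

\begin{lem}[Uniform regularity]\label{l:reg}
If $U_0$ is $1$-flat, then \eqref{eq:unit} has a smooth solution on $[0,\infty)\times\R^2$ with datum $U_0$, such that $U-U_0$ is periodic. It satisfies $\nabla U\in K$ and
\[
|\nabla^2U|+|\nabla^3U|+|\nabla^4U|+|\partial_t\nabla^2U|\le C .
\]
\end{lem}

\begin{proof}
This is standard parabolic theory \cite{LSU}. Extend $A$ from a neighbourhood of $K$ to a smooth, bounded and uniformly positive field, and consider the local smooth solution of the non-divergence form of \eqref{eq:unit}. For $\xi\in\R^2$, the function $\xi\cdot\nabla U$ solves a linear parabolic equation without zeroth order term. By the maximum principle, $\nabla U$ stays in the convex set $K$. Consequently $f=\partial_kU$ is a bounded solution of
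\begin{equation}\label{e:linearised}
f_t+DH(\nabla U)\cdot\nabla f-\dive\big(Da(\nabla U)\nabla f\big)=0 ,
\end{equation}
whose coefficients are bounded and uniformly elliptic. The De Giorgi-Nash estimates on unit cylinders, including those that touch $t=0$, give a uniform H\"older bound on $\nabla U$. Schauder estimates on the same cylinders then give the stated bounds, and the solution is global.
\end{proof}

\subsection{Equations for the second derivatives}

Given a smooth solution $U$ of \eqref{eq:unit} with $\nabla U\in K$, we write
\[
p=\nabla U,\quad M=\nabla^2U,\quad b=DH(p),\quad N=D^2H(p),\quad m=A(p):M,\quad n=N:M=\dive b .
\]
We let $\cL_0f$ be the left-hand side of \eqref{e:linearised}, and we define
\[
\cL f=\cL_0f+nf=f_t+\dive(fb)-\dive\big(Da(p)\nabla f\big).
\]
Thus $\cL$ is in conservation form. For smooth $\Phi$ and $f=(f_1,\dots,f_J)$, we have the chain rule
\begin{equation}\label{e:chain}
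\cL_0\Phi(f)=\Phi_{\alpha}(f)\,\cL_0f_\alpha-\Phi_{\alpha\beta}(f)\,A(p)\nabla f_\alpha\cdot\nabla f_\beta ,
\end{equation}
where repeated indices are summed and the indices on $\Phi$ denote derivatives.

\begin{lem}[A conserved density]\label{l:identities}
Let $\cE=|M||\nabla M|+|M|^3$. Then
\begin{equation}\label{e:Lm}
\cL m=0,
\end{equation}
and
\begin{equation}\label{e:LM}
\cL M=\det M\,\cof N+O(\cE),\qquad \cL n=2\det N\det M+O(\cE).
\end{equation}
\end{lem}

\begin{proof}
For symmetric $2\times2$ matrices, the Cayley-Hamilton theorem applied to $NM$ gives
\begin{equation}\label{e:CH}
MNM=(N:M)\,M-\det M\,\cof N .
\end{equation}
Differentiating \eqref{eq:unit}, we get $\cL_0U_t=0$ and $\cL_0p_k=0$. Since $m=U_t+H(p)$, we deduce from \eqref{e:chain}, \eqref{e:CH} and \eqref{e:a} that
\[
\cL_0m=-A:(MNM)=-nm+\det M\,(A:\cof N)=-nm .
\]
This is \eqref{e:Lm}. Next, differentiating $\cL_0p_k=0$ in $x_l$ yields
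\[
\cL_0M_{kl}+(MNM)_{kl}=\partial_{x_i}\big(\partial_{p_j}\partial_{p_r}a_i(p)\,M_{rl}M_{jk}\big)=O(\cE).
\]
Together with \eqref{e:CH}, this is the first formula in \eqref{e:LM}. Finally, apply \eqref{e:chain} to the function $(p,M)\mapsto D^2H(p):M$, which is linear in $M$. We obtain $\cL n=N:\cL M+O(\cE)$, and $N:\cof N=2\det N$.
\end{proof}

We now fix $\Lambda>0$ such that $-2\Lambda\det D^2H\ge|D^2H|+1$ on $K$, and we set
\[
\theta=|M|-\Lambda n .
\]
This function is smooth where $M\ne0$, and $|\theta|\le C_1|M|$ for some $C_1=C_1(H,K)$. The next proof uses a refined Kato inequality, in the spirit of the one for minimal hypersurfaces \cite{SSY}.

\begin{lem}[A sub-solution where $m$ is small]\label{l:theta}
There are $\eta_0\in(0,1]$ and $\delta,C_0>0$, depending only on $H$ and $K$, such that
\[
\cL\theta\le C_0|M|^2\big(|M|-\delta\big)\qquad\text{wherever } M\neq0 \text{ and } |m|\le\eta_0|M| .
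\]
\end{lem}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $M^\perp$ in the space of symmetric matrices. By \eqref{e:chain} and Lemma~\ref{l:identities},
\begin{equation}\label{e:Ltheta}
\cL\theta=\det M\Big(\frac{M}{|M|}:\cof N-2\Lambda\det N\Big)-\frac{A_{ij}\,(\Pi\partial_iM):(\Pi\partial_jM)}{|M|}+O(\cE).
\end{equation}
The factor in parentheses is at least $1$, by the choice of $\Lambda$.

A non-zero symmetric matrix orthogonal to a positive definite one has negative determinant. By compactness, there is $\eta_0\in(0,1]$ such that
\[
\det M\le-c|M|^2\qquad\text{whenever } |m|\le\eta_0|M|.
\]
We claim that, for such $M\neq 0$, every fully symmetric tensor $T=(T_{ijk})$ satisfies
\[
|\Pi T_1|^2+|\Pi T_2|^2\ge c|T|^2,\qquad\text{where } T_k=(T_{ijk})_{i,j}.
\]
By homogeneity and compactness, it is enough to show that $T=0$ when the left-hand side vanishes. In that case $T_{ijk}=\xi_kM_{ij}$ for some $\xi\in\R^2$. The symmetry in $j,k$ gives $\xi_2M_{i1}-\xi_1M_{i2}=0$ for $i=1,2$. Since $M$ is invertible, $\xi=0$. This proves the claim.

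Apply it to $T=\nabla^3U$. From \eqref{e:Ltheta} and Young's inequality,
\[
\cL\theta\le-c|M|^2-c\frac{|\nabla M|^2}{|M|}+C|M||\nabla M|+C|M|^3\le-c|M|^2+C'|M|^3 . \qedhere
\]
\end{proof}

\subsection{Dissipation}

\begin{lem}[Maximum of sub-solutions]\label{l:kato}
Let $f_1,\dots,f_J$ be smooth in an open set, and let $g$ be measurable and locally bounded. Assume that $\cL f_i\le g$ at each point where $f_i=\max_jf_j$. Then $\cL(\max_jf_j)\le g$ in the sense of distributions.
\end{lem}

\begin{proof}
Let $F_\tau=\tau\log\sum_je^{f_j/\tau}$ and $\lambda_i=e^{(f_i-F_\tau)/\tau}$. Then $\sum\lambda_i=1$ and $0\le F_\tau-\sum\lambda_if_i\le\tau\log J$. By \eqref{e:chain} and convexity,
\[
\cL F_\tau\le\sum_i\lambda_i\cL f_i+|n|\,\tau\log J .
\]
As $\tau\to0$, $F_\tau$ converges uniformly to $\max_jf_j$, and $\lambda_i\to0$ where $f_i<\max_jf_j$. The right-hand side is locally bounded and its upper limit is at most $g$. Fatou's lemma gives the result.
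\end{proof}

By \eqref{e:Lm} and Lemma~\ref{l:kato}, the distribution
\[
\cD=-\cL|m|
\]
is a non-negative measure. For the solutions of Lemma~\ref{l:reg} it is periodic. Testing it against functions of $t$ alone, we obtain
\begin{equation}\label{e:dissipation}
\cD\big((0,\infty)\times\T\big)\le\int_\T|m(0,x)|\dx .
\end{equation}

Lemma~\ref{l:theta} gives a good sign only where $|M|\le\delta$. In the original variables, it fails where $|\nabla^2u^\eps|>\delta/\eps$, that is, inside the viscous layers of strong shocks. There we use a different argument: at such a point, $m$ cannot be small unless a definite amount of $|m|$ is dissipated nearby.

\begin{lem}[Strong interactions dissipate]\label{l:interaction}
There is $\eta\in(0,\eta_0]$, depending only on $H$ and $K$, with the following property. Let $U$ be the solution with an $\eta$-flat datum, and let
\[
Z=\big\{z\in(0,\infty)\times\R^2:\ |M(z)|\ge\delta,\ |m(z)|\le\eta|M(z)|\big\}.
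\]
Then, for every $z\in Z$,
\[
\cD\big(\{z'\in(0,\infty)\times\R^2:\ |z'-z|<1/\eta\}\big)\ge\eta .
\]
\end{lem}

\begin{proof}
Otherwise, for each large integer $j$, the statement with $\eta=1/j$ fails for some solution $U^j$ and some point $z_j=(t_j,x_j)$. We may assume that $x_j=0$. The bounds of Lemma~\ref{l:reg} are uniform in $j$. After extracting a subsequence, we are in one of two cases.
\medskip

\noindent{\sc Case 1: $t_j\to t_*<\infty$.}
The functions $U^j-U^j(0,0)$ converge locally uniformly in $[0,\infty)\times\R^2$, with their first and second space derivatives, to a solution $U$ with affine datum. Each $\partial_kU$ is a bounded solution of \eqref{e:linearised} with constant datum, and the coefficients are bounded with their space derivatives. By the maximum principle, $\partial_kU$ is constant. This contradicts $|\nabla^2U(t_*,0)|\ge\delta$.
\medskip

\noindent{\sc Case 2: $t_j\to\infty$.}
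The functions $U^j(t_j+t,x)-U^j(t_j,0)$ converge in the same sense to a solution $U$ of \eqref{eq:unit} in $\R\times\R^2$, which is smooth by interior regularity. It satisfies $\nabla U\in K$ and
\[
|M(0,0)|\ge\delta,\qquad m(0,0)=0 .
\]
The translated measures $\cD^j$ converge to $-\cL|m|$ in the sense of distributions. Their masses on the balls of radius $j$ tend to zero. Hence $\cL|m|=0$.

So $|m|$ is a weak solution of a linear parabolic equation with smooth coefficients, and it is smooth. It is non-negative and vanishes at the origin. By the strong maximum principle, $m=0$ for $t\le0$. In particular $\dive a(\nabla U(0,\cdot))=0$ in $\R^2$. Each $f=\partial_kU(0,\cdot)$ is then a bounded entire solution of the uniformly elliptic equation $\dive(Da(p)\nabla f)=0$. By Liouville's theorem for equations with bounded coefficients \cite[Chapter~8]{GT}, $f$ is constant. This contradicts $|M(0,0)|\ge\delta$.
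\end{proof}

\subsection{Uniform BV estimate}

\begin{pro}[BV estimate with unit viscosity]\label{p:bv-unit}
Let $\eta$ be given by Lemma~\ref{l:interaction}, and let $U_0$ be $\eta$-flat. Then, for all $T>0$,
\[
\int_\T|\nabla^2U(T,x)|\dx\le C\int_\T|\nabla^2U_0|\dx .
\]
\end{pro}

\begin{proof}
We regard the periodic set $Z$ as a subset of $(0,\infty)\times\T$.
\medskip

\noindent{\sc Step 1: the volume of $Z$.}
Integrate the inequality of Lemma~\ref{l:interaction} over $z\in Z$. By Fubini's theorem, periodicity and \eqref{e:dissipation},
\begin{equation}\label{e:Z}
\eta|Z|\le\frac{4\pi}{3\eta^3}\,\cD\big((0,\infty)\times\T\big)\le C\int_\T|\nabla^2U_0|\dx .
\end{equation}

\noindent{\sc Step 2: the functional \eqref{e:functional}.}
Let $\kappa=\eta/C_1$. For $s>0$, set
\[
\rho_s=\max(m,\,-m,\,\kappa\theta-s).
\]
Near the set $\{M=0\}$ we have $\rho_s=\max(m,-m)$. Hence $\rho_s$ is locally a maximum of smooth functions.

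At a point where $\rho_s=\kappa\theta-s$, we have $|m|<\kappa\theta\le\eta|M|$, so Lemma~\ref{l:theta} applies. If $|M|<\delta$, it gives $\cL\theta\le0$. If $|M|\ge\delta$, the point lies in $Z$, and $\cL\theta\le C$ because $|M|\le C$ by Lemma~\ref{l:reg}. Since $\cL m=0$ and $\cL1=n$, Lemma~\ref{l:kato} yields
\[
\cL\rho_s\le C\,\mathbf 1_Z+s|n| .
\]
Integrate over $(0,T)\times\T$ and let $s\to0$. With $\rho=\max(|m|,\kappa\theta)$, we get
\[
\int_\T\rho(T,x)\dx\le\int_\T\rho(0,x)\dx+C|Z|\le C\int_\T|\nabla^2U_0|\dx ,
\]
where we used $\rho\le C|M|$ and \eqref{e:Z}. Finally $n=\dive b$ has zero mean, so
\[
\kappa\int_\T|M(T,x)|\dx=\kappa\int_\T\theta(T,x)\dx\le\int_\T\rho(T,x)\dx . \qedhere
\]
\end{proof}

\subsection{Proof of convergence}

\begin{proof}[Proof of Theorem~\ref{t:visc}]
The datum $U_0=\eps^{-1}u_0(\eps\,\cdot)$ satisfies $\nabla^kU_0=\eps^{k-1}(\nabla^ku_0)(\eps\,\cdot)$. It is therefore $\eta$-flat for small $\eps$. Both sides of the inequality in Proposition~\ref{p:bv-unit} scale in the same way, and the first estimate follows.

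Next, we recall why
\begin{equation}\label{e:rate}
\|u^\eps(t)-u(t)\|_{L^\infty}\le C\sqrt{\eps t},
\end{equation}
following \cite{CL84}. Maximise
\[
u^\eps(t,x)-u(s,y)-\frac{|x-y|^2}{2\alpha}-\frac{(t-s)^2}{2\beta}-\gamma t\qquad\text{over } s,t\in[0,T],\ x,y\in\R^2.
\]
The maximum is attained by periodicity. If $s,t>0$ there, then $\nabla^2u^\eps\le I/\alpha$, and the two equations give $\gamma\le\eps\max_K\tr A/\alpha$. So, for $\gamma=2\eps\max_K\tr A/\alpha$, the maximum is attained at $s=0$ or $t=0$. Letting $\beta\to0$, we find $u^\eps-u\le C\alpha+C\eps t/\alpha$. We optimise in $\alpha$. The lower bound is symmetric.

By \eqref{e:rate} and lower semicontinuity of the total variation,
\begin{equation}\label{e:bv-torus}
|\nabla^2u(t)|(\T)\le C\|\nabla^2u_0\|_{L^1(\T)} .
\end{equation}
The function $f=u^\eps(t)-u(t)$ is periodic and satisfies $\|\nabla f\|^2_{L^2(\T)}\le\|f\|_{L^\infty}|\Delta f|(\T)$. This gives the second estimate.
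\end{proof}

\section{BV estimates for viscosity solutions}\label{s:bv}

We will use Poincar\'e's inequality and the planar embedding $W^{2,1}\subset L^\infty$ in the following form. If $f$ is Lipschitz, $\nabla f\in\BV(B_r)$ and $\bar p$ is the mean of $\nabla f$ over $B_r$, then
\begin{equation}\label{e:osc}
r^{-1}\|\nabla f-\bar p\|_{L^1(B_r)}+\osc_{B_r}\,(f-\bar p\cdot x)\le C|\nabla^2f|(B_r),
\end{equation}
with a universal constant.

\subsection{Localisation}

We call a datum \emph{elementary} if it is the sum of an affine function and of a function in $C_c^\infty(\R^2)$.

\begin{lem}[Reduction to elementary data]\label{l:local}
Let $K'=K+\overline B_\gamma$ with $\gamma>0$. Suppose that \eqref{e:bv} holds for all elementary data with gradient in $K'$. Then \eqref{e:bv-loc} holds for all data satisfying \eqref{e:data}, with a constant that may also depend on $\gamma$.
\end{lem}

\begin{proof}
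Using a slowly varying function of $\log|x|$, we find $R_0>1$ and $\chi\in C_c^\infty(B_{R_0};[0,1])$ such that $\chi=1$ on $B_1$ and $|x||\nabla\chi|\diam K\le\gamma$. Given $R>0$, let $\bar p\in K$ be the mean of $v_0$ over $B_{R_0R}$, and set
\[
\ell(x)=u_0(0)+\bar p\cdot x,\qquad \chi_R=\chi(\cdot/R),\qquad \tilde u_0=\ell+\chi_R(u_0-\ell).
\]
Since $|u_0-\ell|\le|x|\diam K$,
\[
\nabla\tilde u_0=\chi_Rv_0+(1-\chi_R)\bar p+(u_0-\ell)\nabla\chi_R\in K' .
\]
By the Leibniz rule and \eqref{e:osc}, $|\nabla^2\tilde u_0|(\R^2)\le C|\nabla v_0|(B_{R_0R})$.

The mollifications of $\tilde u_0$ are elementary, have gradient in $K'$, and obey the same bound. By the contraction property and lower semicontinuity, the solution $\tilde u$ with datum $\tilde u_0$ satisfies $|\nabla^2\tilde u(t)|(\R^2)\le C|\nabla v_0|(B_{R_0R})$. Finally $\tilde u_0=u_0$ in $B_R$. So $\tilde u(t)=u(t)$ in $B_r$ if we choose $R=r+Ct$.
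\end{proof}

\subsection{Definite Hessians}

\begin{lem}[The uniformly convex case]\label{l:convex}
If $D^2H$ is positive definite on $K$, then \eqref{e:bv} holds for all elementary data with gradient in $K$.
\end{lem}

\begin{proof}
We modify $H$ away from $K$ so that $cI\le D^2H\le CI$ in $\R^2$. To do so, cut $H$ off and add a large multiple of a smooth convex function that vanishes near $K$, has bounded Hessian, and is uniformly convex outside a small neighbourhood of $K$. By scaling we may take $t=1$. With $L$ the Legendre transform of $H$, the Hopf-Lax formula reads
\[
f(x):=u(1,x)=\min_y\{u_0(y)+L(x-y)\}.
\]
Hence $\nabla^2f\le CI$, and the singular part of the measure $\nabla^2f$ is non-positive. Let $\lambda(x)\in[0,C]$ be the positive part of the largest eigenvalue of the Alexandrov Hessian of $f$. Since $f$ is affine outside a compact set, $\Delta f$ has zero total mass. Therefore
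\[
|\nabla^2f|(\R^2)\le4\int\lambda\dx .
\]

If $y$ is a minimiser for $x$, then $x=\Phi(y):=y+DH(\nabla u_0(y))$. Moreover, for all $h$,
\begin{equation}\label{e:touch}
f(x+h)-f(x)\le u_0(y+h)-u_0(y),\qquad u_0(y+h)-u_0(y)\ge\nabla u_0(y)\cdot h-C|h|^2 .
\end{equation}
Let $Y$ be the set of minimisers $y$, for all $x$, at which $|\nabla^2u_0(y)|>1$. The first inequality in \eqref{e:touch} gives $\lambda(x)\le|\nabla^2u_0(y)|$ for a.e.\ $x$. By the area formula,
\[
\int_{\R^2\setminus\Phi(Y)}\lambda\dx\le\int_{\{|\nabla^2u_0|\le1\}}|\nabla^2u_0|\,|\det\nabla\Phi|\,\mathrm dy\le C\|\nabla^2u_0\|_{L^1}.
\]

It remains to bound the area of $\Phi(Y)$. For $y\in Y$, let $r(y)>0$ be the largest $r$ such that $\int_{B_r(y)}|\nabla^2u_0|\ge r^2$. These radii are bounded. By Vitali's lemma there are disjoint balls $B_{r_i}(y_i)$, with $r_i=r(y_i)$, such that the balls $B_{5r_i}(y_i)$ cover $Y$. In particular $\sum r_i^2\le\|\nabla^2u_0\|_{L^1}$.

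By maximality of $r_i$ and \eqref{e:osc}, there is $p_i\in K$ such that the oscillation of $u_0(y)-p_i\cdot y$ on $B_{6r_i}(y_i)$ is at most $Cr_i^2$. For $y\in Y\cap B_{5r_i}(y_i)$, the second inequality in \eqref{e:touch} with $|h|=r_i$ gives $|\nabla u_0(y)-p_i|\le Cr_i$. So $\Phi(y)$ lies within distance $Cr_i$ of $y_i+DH(p_i)$. We conclude that $|\Phi(Y)|\le C\sum r_i^2\le C\|\nabla^2u_0\|_{L^1}$.
\end{proof}

\subsection{Proofs of Theorems~\ref{t:bv} and~\ref{t:link}}

\begin{proof}[Proof of Theorem~\ref{t:bv}]
Choose $\gamma>0$ such that $\det D^2H$ does not vanish on $K'=K+\overline B_\gamma$. It has a constant sign there. By Lemma~\ref{l:local}, it is enough to prove \eqref{e:bv} for an elementary datum $u_0=\ell+\phi$ with gradient in $K'$, where $\ell$ is affine and $\phi\in C_c^\infty$. Then \eqref{e:bv-loc} follows, and so does \eqref{e:bv} for general data by letting $r\to\infty$.

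If the determinant is positive, we use Lemma~\ref{l:convex}, after applying \eqref{e:sym} if necessary.

If it is negative, let $R$ be so large that $B_R$ contains the support of $\phi$. Extend $\phi$ periodically from $[-R,R]^2$. The solution with this new datum satisfies \eqref{e:bv-torus}, applied with $K'$, and the constant does not depend on $R$. At time $t$ it coincides with $u(t)$ in $B_{R-Ct}$. Hence $|\nabla^2u(t)|(B_{R-Ct})\le C\|\nabla^2u_0\|_{L^1(\R^2)}$, and we let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:link}]
Let $v=\nabla u$. By \eqref{e:bv-loc}, the space derivatives of $v$ and of $H(v)$ are locally finite measures in $[0,\infty)\times\R^2$. The same is true of $v_t=-\nabla(H(v))$. So $v\in\BV_\loc$, and Proposition~\ref{p:criterion} shows that $v$ is the unique entropy solution.
\end{proof}

\section{Classification of Hamiltonians: proof of Theorem~\ref{t:class}}\label{s:class}

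\begin{proof}[Proof of Theorem~\ref{t:class}~\ref{i:uniq}]
If $\det D^2H\le0$, uniqueness follows from Proposition~\ref{p:criterion}~\ref{c:2}. Conversely, let $\det D^2H(p_0)>0$. By \eqref{e:sym} we may assume that $D^2H(p_0)$ is positive definite. Let $b_0=DH(p_0)$ and
\[
\ell(p)=H(p_0)+b_0\cdot(p-p_0)+\gamma .
\]
For small $\gamma>0$, the connected component $K$ of $\{H\le\ell\}$ containing $p_0$ is a smooth uniformly convex body, and $H=\ell$ on $\partial K$. Let $u_0(x)=\max_{p\in K}p\cdot x$. This datum is convex, so it satisfies \eqref{e:data}.

By Hopf's formula \cite{BE}, the viscosity solution is $u(t,x)=\max_{p\in K}(p\cdot x-tH(p))$. It is convex in $(t,x)$, so $\nabla u$ is an entropy solution by Proposition~\ref{p:criterion}~\ref{c:1}.

Consider also the convex function $w(t,x)=u_0(x-tb_0)-t\ell(0)$. It is smooth away from the line $x=tb_0$. There $\nabla w\in\partial K$ and $w_t=-\ell(\nabla w)=-H(\nabla w)$. So $\nabla w$ is a weak solution in $\BV_\loc$ whose jump set is $\cH^2$-negligible. It is thus an entropy solution. However,
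\[
u(t,tb_0)\ge t\big(p_0\cdot b_0-H(p_0)\big)=w(t,tb_0)+\gamma t .
\]
The two entropy solutions have different potentials, so they are different.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:class}~\ref{i:bv}]
Sufficiency is Theorem~\ref{t:bv}. Conversely, assume that \eqref{e:bv} holds when $K$ is a ball centred at $p_0$. Let $Q(p)=\frac12D^2H(p_0)p\cdot p$, which is not identically zero. We show that $d=2$ and that $Q$ is non-degenerate.
\medskip

\noindent{\sc Step 1: reduction to $Q$.}
Let $w_0\in C_c^\infty(\R^d)$ and $b_0=DH(p_0)$. The solution with datum $p_0\cdot x+\lambda w_0$ is
\[
p_0\cdot x-tH(p_0)+\lambda w^\lambda(\lambda t,x-tb_0),
\]
where $w^\lambda$ has datum $w_0$ and Hamiltonian $\lambda^{-2}\big(H(p_0+\lambda p)-H(p_0)-\lambda b_0\cdot p\big)$. These Hamiltonians converge locally uniformly to $Q$ as $\lambda\to0$. Hence the solution $w$ of $w_t+Q(\nabla w)=0$ with datum $w_0$ satisfies
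\begin{equation}\label{e:bvQ}
|\nabla^2w(t)|(\R^d)\le C\|\nabla^2w_0\|_{L^1}\qquad\text{for all }t>0,
\end{equation}
with $C$ independent of $w_0$. This property is preserved by linear changes of variables and by $Q\mapsto-Q$. Below, $\phi$ denotes a smooth function supported in the unit ball, with $0\le\phi\le1=\phi(0)$.
\medskip

\noindent{\sc Step 2: $Q$ has rank one on no plane.}
Otherwise we may assume that $Q(p_1,p_2,0,\dots,0)=p_1^2/2$. Write $x=(x_1,x_2,x')$ and take $w_0=-\phi(x_1,x_2)\chi(x'/R)$, where $R\ge1$ and $\chi\in C_c^\infty(\R^{d-2})$ equals $1$ on the unit ball. If $d=2$, omit $\chi$. Then $\|\nabla^2w_0\|_{L^1}\le CR^{d-2}$. Given $t$, for large $R$ and $|x'|\le R/2$, the finite speed of propagation gives
\[
w(t,x)=\min_{y\in\R}\Big\{-\phi(y,x_2)+\frac{(x_1-y)^2}{2t}\Big\}.
\]
For $|x_1|\le\sqrt t$, this function of $x_2$ vanishes for $|x_2|\ge1$ and is at most $-1/2$ at $x_2=0$. Its derivative thus has total variation at least $1$. Hence $|\nabla^2w(t)|(\R^d)\ge c\sqrt t\,R^{d-2}$, which contradicts \eqref{e:bvQ} for large $t$.
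\medskip

\noindent{\sc Step 3: $Q$ is not definite if $d\ge3$.}
Otherwise we may assume that $Q=|p|^2/2$. Take $w_0=-\phi$ and $t\ge1$. By the Hopf-Lax formula, $w(t,x)\le-1/2$ for $|x|\le\sqrt t$, and $w(t,x)=0$ for $|x|\ge3\sqrt t$. On each line parallel to $e_1$ that meets $B_{\sqrt t}$, the total variation of $\partial_1w$ is at least $c/\sqrt t$. Hence $|\nabla^2w(t)|(\R^d)\ge c\,t^{(d-2)/2}$, which again contradicts \eqref{e:bvQ}.
\medskip

\noindent{\sc Step 4: conclusion.}
If $Q$ is degenerate, take $\xi\ne0$ in its kernel and $e$ with $Q(e)\neq0$. Then $Q$ has rank one on the plane spanned by $e$ and $\xi$, which Step~2 excludes. So $Q$ is non-degenerate.

Suppose that $d\ge3$. By Step~3, $Q$ is indefinite, so there is $\xi\neq0$ with $Q(\xi)=0$. The hyperplane that is $Q$-orthogonal to $\xi$ has dimension $d-1>d/2$. Therefore $Q$ does not vanish identically on it, and it contains a vector $e$ with $Q(e)\neq0$. Once more $Q$ has rank one on the plane spanned by $e$ and $\xi$. Hence $d=2$.
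\end{proof}

\end{document}
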